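# Instantons and the formal loop space

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

The supersymmetric sigma model of a smooth projective variety $X$ is known to mathematicians through two approximations. The chiral de Rham complex $\Omega_X^{ch}$ of Malikov, Schechtman and Vaintrob [MSV] keeps all oscillations of the string, but only near constant maps. Its cohomology is a vertex algebra, the perturbative part of the half-twisted model [Ka]. Quantum cohomology takes account of all rational curves, or instantons, but keeps only the states of conformal weight zero. Physics predicts a single vertex algebra combining the two.

Borisov [Bo2] named the instanton corrections to $\Omega_X^{ch}$ as the main open problem in the vertex algebra approach to mirror symmetry. Malikov and Schechtman [MS] asked for a conformal vertex algebra with quantum cohomology in weight zero. The constructions known to us [Bo1], [MS], [FL] depend on a toric presentation of $X$. For a general target, Frenkel, Losev and Nekrasov [FLN] wrote correlation functions of jet observables as integrals over stable maps, and found that they diverge at the boundary. At the topological level, algebraic loop spaces have been related to quantum cohomology for toric varieties [AK] and to symplectic cohomology for affine varieties [Bu].

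In this paper we construct the instanton-corrected vertex algebra for every smooth complex projective variety (Theorem 2.1.1). It is a conformal vertex algebra over the Novikov ring, obtained by deforming the products on $H^*(X,\Omega_X^{ch})$ and introducing a differential. Its weight zero part is the small quantum cohomology of $X$. If $c_1(X)=0$, its character is the elliptic genus. The differential is nonzero in general, in agreement with the findings of [MS] for projective space and of [TY] for $(0,2)$ models.

We start from the theorem of Kapranov and Vasserot [KV] that $\Omega_X^{ch}$ consists of distributions on the formal loop space $\mathcal L(X)$. Points of this space are Laurent series with nilpotent polar part. Although such loops are infinitesimal, they detect rational curves. Attach a stable map to the centre of a formal disc, and smooth the node by $tw=q$ with $q$ nilpotent. Since $w=q/t$, the boundary of the disc is a point of $\mathcal L(X)$. The spaces of these *stable discs* are correspondences from $\mathcal L(X)^n$ to $\mathcal L(X)$, and we let them act on distributions.

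There are two difficulties. The first is the divergence of the integrals. The poles are holomorphic, so the integrals have canonical principal values [HL]; compare [LZ]. Their failure to commute with $\bar\partial$ is a sum of residues, and each residue is a composite of two operations. These relations give the differential and the Borcherds identity together, much as residues along diagonals give the Jacobi identity in [BD].

The second difficulty is that spaces of stable maps are obstructed. We need a virtual fundamental current of pure Hodge type which factorizes along the boundary to infinite order. We construct one by allowing small poles where the curve crosses auxiliary hypersurfaces. Marking curves by hypersurfaces and integrating against Thom forms are familiar in symplectic geometry [CM], [CLW], as is chain-level Gromov–Witten theory [HH]. Our comparison with the algebraic virtual class follows the limit cone method of Siebert [S].

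We do not treat convergence in the Novikov variables, $N=2$ symmetry, or the comparison with the algebras of [Bo1].

## 2. Delta-forms on the formal loop space

**(2.1) Statement of the theorem.** Let $X$ be a connected smooth complex projective variety of dimension $r$. Degrees refer to a fixed projective embedding. The letter $\beta$ runs over sums of classes of rational curves in $H_2(X,\mathbb Z)/\text{torsion}$. The Novikov ring $\Lambda$ of formal series $\sum c_\beta Q^\beta$ is a local domain with maximal ideal $\mathfrak m$. Its quotient $\Lambda_m$ by the terms of degree $>m$ is finite-dimensional.

All vertex algebras are superalgebras. Put $H=H^*(X,\Omega_X^{ch})=\bigoplus_{h\ge0}H_h$, where $h$ is the conformal weight. Each $H_h$ is finite-dimensional, and is bigraded by fermion number and cohomological degree. Hodge theory identifies $H_0$ with $H^*(X,\mathbb C)$.

**(2.1.1) Theorem.** *The operations (4.1.2) below define a vertex algebra $\mathbb H=\bigoplus_{h\ge 0}\mathbb H_h$ over $\Lambda$, independent of the auxiliary choices up to canonical isomorphism. It has the following properties.*

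*(a) $\mathbb H$ is the cohomology of $H\otimes\Lambda$ for a weight-preserving differential $D=\sum_{\beta\ne0}Q^\beta D_\beta$, where $D_\beta$ has bidegree $(-c_1\cdot\beta,\,1-c_1\cdot\beta)$. Its products are induced by chain maps which reduce modulo $\mathfrak m$ to the products of $H$.*

*(b) $D$ vanishes in weight zero, and $\mathbb H_0$ with the product $a_{(-1)}b$ is the small quantum cohomology ring of $X$.*

*(c) $\mathbb H$ is conformal of central charge zero. The chiral de Rham differential deforms to an odd derivation $\partial$ with $\partial^2=0$. The Virasoro vector is $\partial$-exact, and the cohomology of $\partial$ is $\mathbb H_0$.*

*(d) If $c_1(X)=0$ rationally, the Euler character of $\mathbb H\otimes_\Lambda\operatorname{Frac}\Lambda$, graded by weight and fermion number, is that of $H$, namely the elliptic genus of $X$.*

The proof is completed in (5.5).

**(2.2) Generalities on thick manifolds.** Let $I,J$ be countable sets. Write $\mathbb A^I$ for the projective limit of the spaces $\mathbb A^{I_0}$, with $I_0\subset I$ finite. Write $\widehat{\mathbb A}^J$ for the union of the finite subschemes $Z\subset\mathbb A^{J_0}$ supported at the origin, with $J_0\subset J$ finite. A *thick manifold* is a space locally of the form
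$$P=N\times\mathbb A^I\times\widehat{\mathbb A}^J,$$
where $N$ is a complex manifold. Its *core* is $P^0=N\times\mathbb A^I$.

A morphism covers a holomorphic map of the factors $N$, and sends each $N\times\mathbb A^I\times Z$ into a subspace of the same kind. There, each of its components is holomorphic along $N$ and polynomial in finitely many coordinates of $\mathbb A^I$. Smooth functions and forms are defined in the same way, with smooth coefficients on $N$. Only $N$ carries antiholomorphic variables, and nilpotents are substituted by the holomorphic Taylor formula.

A *delta-form* on $P$ is locally a finite sum of expressions $\alpha\wedge E[P^0]$. Here $\alpha$ is a smooth form on $P^0$, $[P^0]$ is the integration current, and $E$ is a monomial in Lie derivatives and contractions along the coordinate vector fields of $\widehat{\mathbb A}^J$. We give $[P^0]$ bidegree $(0,0)$. A delta-form is thus a current on some $N\times\mathbb A^{I_0}\times Z$. It is pushed forward when $Z$ grows and pulled back when $I_0$ grows. Smooth forms, $\partial$, $\bar\partial$ and contractions act in the usual way.

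A morphism is *transversal* if, in suitable coordinates, it is a map over $\widehat{\mathbb A}^J$, with the same $J$ for source and target. It is a *fibration* if, in suitable coordinates, it is a map
$$F\times N\times\mathbb A^I\times\widehat{\mathbb A}^{J'}\longrightarrow N\times\mathbb A^I\times\widehat{\mathbb A}^J$$
over $N\times\mathbb A^I$, where $F$ is a complex manifold.

**(2.2.1) Lemma.** *(a) The notion of delta-form is independent of coordinates.*

*(b) Delta-forms have inverse images under transversal maps. They have direct images under fibrations which are proper on their support.*

*(c) If $f:P'\to P$ is transversal and $g:P''\to P$ is a fibration, their base changes $f',g'$ are of the same kinds, and $f^*g_*=g'_*f'^*$.*

*Proof:* (a) A coordinate change carries $N\times\mathbb A^I\times Z$ onto a subspace of some $N\times\mathbb A^I\times Z'$ given by finitely many equations. The finite-dimensional approximations are therefore related by closed embeddings and smooth maps. Currents are transported by direct image along the former and inverse image along the latter; cf. [KV, 5.3.3]. By the chain rule, the result is again a delta-form.

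(b) On the support of a given delta-form, a fibration is a base change of a map of finite-dimensional spaces. Take the direct image of currents there. Its coefficients are integrals over $F$, so it is a delta-form.

Define $f^*$ by substitution in $\alpha$. For a submersion this is the inverse image of currents. For the inclusion of a slice $P'\times\{0\}\subset P'\times U$, it is the value at $0$ of a smooth family of currents. Both operations are intrinsic. Any transversal map factors locally into a slice and a submersion: add independent parameters to its components along $N\times\mathbb A^I$.

(c) The equations of the fibre product are solved by successive approximation in the nilpotent variables, which gives the required coordinates. The formula is evident if $f$ is a projection, and is Fubini's theorem if $f$ is a slice. ∎

We shall also multiply delta-forms by currents in the coordinates of $F$. The direct image is still a delta-form, since it pairs these currents with smooth coefficients. Part (c) persists, by approximating the currents by smooth forms.

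**(2.3) Reminder on formal loops.** The space $\mathcal L=\mathcal L(X)$ represents the functor $R\mapsto X(R((t))^{\surd})$, where $R((t))^\surd$ is the ring of Laurent series with nilpotent polar coefficients. In étale coordinates a loop is a series $\gamma(t)=\sum\gamma_kt^k$ with $\gamma_k$ nilpotent for $k<0$ [KV, 2.4.2, 2.6.1]. We suppress vector indices. Thus $\mathcal L$ is a thick manifold whose core is the arc space $\mathcal L^0$.

The delta-forms with algebraic coefficients make up the de Rham complex of [KV, 5.4], which is $\Omega_X^{ch}$ by [KV, Theorem 6.3.1]. The vacuum is $1=[\mathcal L^0]$. In coordinates, the generating fields are multiplication by functions of $\gamma(z)$, multiplication by $d\gamma(z)$, and Lie derivative and contraction along
$$\sum_{k\in\mathbb Z}z^{-k-1}\,\partial/\partial\gamma_k. \tag{2.3.1}$$

Let $V$ be the space of all delta-forms on $\mathcal L$. Each weight component of $\Omega_X^{ch}$ has a finite filtration whose quotients are vector bundles [MSV]. By the Dolbeault lemma and GAGA, the cohomology of $(V,\bar\partial)$ is $H$.

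Let $G_k$ be contraction with the vector field $\delta\gamma=t^{k+1}\gamma'(t)$. Then $[\partial,G_0]$ is the weight operator. Rewriting a loop in the coordinate $\lambda t$ gives a map $\mathbb C^*\times\mathcal L\to\mathcal L$. The inverse image of $a\in V_h$ under this map is
$$a\langle\lambda\rangle=\lambda^{-h}\,(a-d\log\lambda\wedge G_0a). \tag{2.3.2}$$

Finally, let $\mathcal A$ be the space of *formal annuli*. An $R$-point is a nilpotent $q\in R$ together with a map $\operatorname{Spec}R[[t,w]]/(tw-q)\to X$. In coordinates the map is
$$\gamma_0+\sum_{k>0}\gamma_kt^k+\sum_{k>0}u_kw^k .$$
Expansion in $t$ and expansion in $w$ give two maps $\mathcal A\to\mathcal L$, with polar coefficients
$$\gamma_{-k}=q^ku_k,\qquad u_{-k}=q^k\gamma_k\qquad(k>0). \tag{2.3.3}$$

## 3. Construction of the spaces of stable discs

Until (5.5) we fix $m$, and consider pairs $(n,\beta)\neq(1,0)$ with $1\le n\le3$ and $\deg\beta\le m$.

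**(3.1) Coordinates on rational curves.** Put $\mathcal M_{n,\beta}=\overline{\mathcal M}_{0,n+1}(X,\beta)$. Its points are written $p=(C,f)$, with *inputs* $x_1,\dots,x_n$ and *output* $x_\infty$. Let $\mathfrak M$ be the stack of the underlying pointed prestable curves.

A node $e$ is *essential* if it separates $x_\infty$ from a nonempty set $A$ of inputs. Cutting at $e$ gives an outer map $p'$, which contains $x_\infty$, and an inner map $p''$. The node is the output of $p''$. It is also an input $x_A$ of $p'$, which we put in the place of $x_{\max A}$. Primes will always refer to these two pieces. By stability, a map has at most one node with given $(A,\beta'')$. The maps which have one form the closed substack $\mathcal M_{n',\beta'}\times_X\mathcal M_{n'',\beta''}$.

Let $t_i:C\to\mathbb P^1$ have degree one on the component of $x_i$, contract the other components, and satisfy $t_i(x_i)=0$, $t_i(x_\infty)=\infty$. Define $w$ in the same way on the component of $x_\infty$, with $w(x_\infty)=0$, $w(x_n)=\infty$. These functions exist in families and are unique up to scale. We choose the scales locally; no construction will depend on them.

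Near a curve with an essential node $e$, every curve is obtained uniquely by plumbing two pieces according to $t'_Aw''=q_e$. The pieces are recovered by contracting one side or the other. The new marked points are the images of $x_{\max A}$ and of $x_\infty$, respectively. Contractions at different nodes commute.

Introduce a variable $q$ and put $t=q/w$. On a smooth curve we have
$$t=z_i+\lambda_it_i,\qquad z_n=0, \tag{3.1.1}$$
which defines functions $z_i,\lambda_i$ of the curve and of $q$. Under plumbing, with $q''=q_e$,
$$z_j=z'_A+\lambda'_Az''_j,\qquad \lambda_j=\lambda'_A\lambda''_j\qquad (j\in A), \tag{3.1.2}$$
while $z_j=z'_j$ and $\lambda_j=\lambda'_j$ for $j\notin A$. By induction on the number of essential nodes we obtain, up to units,
$$\lambda_i\sim q\prod_{e:\ i\in A(e)}q_e,\qquad z_i-z_j\sim q\prod_{e:\ i,j\in A(e)}q_e. \tag{3.1.3}$$

**(3.2) Windows.** A *window* is a triple $W=(U,\phi,K)$, where $U\subset X$ is Zariski open, $\phi=(\phi_1,\dots,\phi_r):U\to\mathbb A^r$ is étale, and $K$ is a positive integer. We impose two conditions. The closure of $\Sigma_W=\{\phi_1=0\}$ contains no rational curve of degree $\le m$. The bundle $u^*T_X(K)$ is globally generated for every $u:\mathbb P^1\to X$ of degree $\le m$. The second condition holds for large $K$, because some twist of $T_X$ is globally generated.

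Windows are called disjoint if their hypersurfaces $\Sigma_W$ are disjoint. A point $y$ of a stable map is *good* if it is neither marked nor a node, and is a simple zero of $\phi_1\circ f$ for one of the chosen windows.

**(3.2.1) Lemma.** *There is a finite set of disjoint windows such that every nonconstant component of every map in the $\mathcal M_{n,\beta}$ has a good point. It can be chosen disjoint from any given finite set of windows.*

*Proof:* The nonconstant maps $u:\mathbb P^1\to X$ of degree $\le m$ form a scheme of finite type. Containing the image of $u$ imposes at least $k+1$ conditions on hypersurfaces of degree $k$. So a general hypersurface of large degree contains none of these curves.

Given finitely many windows and a map $u$, choose such a hypersurface meeting $u$ transversally outside the closures of the given $\Sigma_W$. A Zariski neighbourhood of an intersection point gives a new window, disjoint from the old ones.

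The maps $u$ with more than $m+4$ transversal intersection points form a Zariski open set. We have just seen that adding windows enlarges this set unless it is everything. By Noetherian induction, finitely many windows suffice. A component of one of our stable maps has at most $m+4$ special points. ∎

Let $\mathcal G_{n,\beta}$ be the space of pairs $(p,y)$ with $y$ good. It is étale and separated over $\mathcal M_{n,\beta}$.

**(3.2.2) Lemma.** *There are continuous compactly supported functions $\rho:\mathcal G_{n,\beta}\to[0,1]$ such that:*

*(a) cutting an essential node does not change $\rho(y)$;*

*(b) every nonconstant component has a good point with $\rho(y)>1/2$.*

*Proof:* Use induction on $n+\deg\beta$. Condition (a) prescribes $\rho$ over the closed set of maps with an essential node. The prescriptions agree by induction. Extend with compact support by Tietze's theorem.

Condition (b) is open, so it holds near this closed set. The points of $\mathcal M_{n,\beta}$ where it fails form a compact set. Take the maximum of $\rho$ with finitely many bump functions supported over maps without essential nodes. ∎

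**(3.3) Perturbed maps.** For $p=(C,f)$ put
$$Y_p=\{y:\rho(y)\ge1/4\},\qquad Y^0_p=\{y:\rho(y)\ge1/2\}.$$
Choose small disjoint discs $\mathbb D_y$ around the points of $Y_p$, and smaller closed discs $\mathbb D'_y$. Carry them to nearby curves in a versal deformation of the pointed curve $C$.

A *perturbed map* consists of a nearby pointed curve, a holomorphic map $\tilde f$ from the complement of the $\mathbb D'_y$ to $X$, holomorphic maps $f_y:\mathbb D_y\to X$, and small vectors $s_{y,k}\in\mathbb C^r$. The maps are close to $f$ and satisfy
$$\phi\circ\tilde f=\phi\circ f_y+\sum_{k=1}^{K}s_{y,k}\,(\phi_1\circ f_y)^{-k}\qquad\text{on }\mathbb D_y\setminus\mathbb D'_y, \tag{3.3.1}$$
where $(U,\phi,K)$ is the window of $y$. By analytic continuation, the germ of this moduli problem does not depend on the discs.

Write $s_j$, $j\in S_p$, for the components of all the $s_{y,k}$. Let $S_p^0\subset S_p$ index those with $y\in Y_p^0$.

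**(3.3.2) Proposition.** *(a) Perturbed maps form the germ of a complex orbifold $[\mathcal N_p/\operatorname{Aut}p]$. The map*
$$\mathcal N_p\longrightarrow\mathfrak M\times X\times\mathbb C^{S_p\setminus S_p^0},$$
*given by the curve, $\tilde f(x_\infty)$ and the $s_j$, is a submersion.*

*(b) The zero locus of $s$ is the germ of $\mathcal M_{n,\beta}$, with its standard obstruction theory over $\mathfrak M$.*

*(c) Allowing $\tilde f$ to have nilpotent polar parts at the $n+1$ marked points gives a thick manifold $\widetilde{\mathcal N}_p$ with core $\mathcal N_p$. The polar coefficients are its nilpotent coordinates.*

*Proof:* Reglue a neighbourhood of the graph of $f$ over each annulus by $\phi\mapsto\phi+\sum s_{y,k}\phi_1^{-k}$. This gives a submersion over the versal curve, depending holomorphically on $s$, whose sections are the perturbed maps. They form a complex space by the relative Douady theorem [P]. Its relative deformation theory at $s=0$ is governed by $R\Gamma(C,f^*T_X)$.

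Now let the $s_j$ with $j\in S_p^0$ vary as well. By (3.3.1), the bundle $f^*T_X$ is replaced by $E=f^*T_X(\sum_{y\in Y_p^0}K_y\,y)$. This bundle is globally generated on each component of the tree $C$. Hence $H^1(C,E(-x_\infty))=0$, which gives smoothness and the submersion. Reparametrizations are removed as for stable maps, by marking transversal intersections with local hypersurfaces outside the discs. This proves (a).

The obstruction theory of sections commutes with base change to $s=0$. On the unobstructed space $\mathcal N_p$ it is the cotangent complex over $\mathfrak M\times\mathbb C^{S_p}$. This proves (b).

For (c), reglue also around the marked points, by adding polar parts of bounded order in $t_i$ or $w$. The same vanishing shows that the resulting space is smooth over the space of polar parts. Complete along the locus where they vanish and let the order grow. Over a ball in $\mathcal N_p$, formal smoothness gives compatible product decompositions. ∎

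For $\tilde p\in\mathcal M_{n,\beta}$ near $p$, every point of $Y_{\tilde p}$ is the continuation of a point of $Y_p$, since $\rho$ has compact support. Hence
$$\widetilde{\mathcal N}_{\tilde p}=\{s_j=0,\ j\in S_p\setminus S_{\tilde p}\}\subset\widetilde{\mathcal N}_p \tag{3.3.3}$$
as germs at $\tilde p$. Only points with $\rho(y)=1/4$ can drop out of $Y_p$, so these equations are independent.

**(3.4) Stable discs.** Expansion in $t_i$ and in $w$ gives maps $\operatorname{ev}_i,\operatorname{ev}_\infty:\widetilde{\mathcal N}_p\to\mathcal L$. The space of (perturbed) *stable discs* is
$$\mathcal D_p=\mathcal A\times_{\mathcal L}\widetilde{\mathcal N}_p,$$
where both factors are expanded in $w$. Expansion of the annulus in $t$ gives $\operatorname{out}:\mathcal D_p\to\mathcal L$.

**(3.4.1) Proposition.** *(a) $\mathcal D_p$ is a thick manifold. The map $(q,\operatorname{ev}_1,\dots,\operatorname{ev}_n)$ to $\widehat{\mathbb A}^1\times\mathcal L^n$ is transversal. The map $\operatorname{out}$ is a fibration, and the $q_e$ and the $s_j$, $j\notin S_p^0$, can be included among its fibre coordinates.*

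*(b) If $e$ is an essential node, the formal completions of $\widetilde{\mathcal N}_p$ and $\mathcal D_p$ along $q_e=0$ are*
$$\widetilde{\mathcal N}_{p'}\times_{\mathcal L}\mathcal D_{p''}\qquad\text{and}\qquad\mathcal D_{p'}\times_{\mathcal L}\mathcal D_{p''}.$$
*The fibre products are taken with respect to $\operatorname{ev}_A$ and $\operatorname{out}$.*

*Proof:* (a) By (2.3.3), the fibre product sets the polar coefficients at $x_\infty$ equal to $q^k\gamma_k$. So coordinates on $\mathcal D_p$ are those of $\mathcal N_p$, the $\gamma_k$ with $k>0$, the variable $q$, and the polar coefficients at the inputs. By (3.3.2)(a), the first group may include $\gamma_0$, the $q_e$ and the indicated $s_j$. The output has regular part $\sum_{k\ge0}\gamma_kt^k$.

(b) By (3.2.2)(a), $Y_p=Y_{p'}\sqcup Y_{p''}$. If $q_e$ is nilpotent, a map on the plumbed curve gives maps on the two punctured pieces, and a formal annulus at the node. By (2.3.3), the two maps have nilpotent polar parts at the punctures. Conversely, such data glue when their expansions agree. The series at the node converges because its two expansions do. ∎

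**(3.5) The virtual current.** Let $\mathcal F$ be the sheaf on the stack $\mathcal M_{n,\beta}$ whose stalk at $p$ consists of germs of smooth functions on $\widetilde{\mathcal N}_p$, with restrictions given by (3.3.3). Near $p$ it is a quotient of the sheaf of smooth functions on $\widetilde{\mathcal N}_p$. So it has partitions of unity.

**(3.5.1) Lemma.** *There are sections $\chi=(\chi_y)$ of the inverse images of $\mathcal F$ on the $\mathcal G_{n,\beta}$ such that:*

*(a) the germ $\chi_y$ is $0$ if $\rho(y)\le1/3$, and is $1$ if $\rho(y)\ge1/2$;*

*(b) on the completion along an essential node, $\chi_y$ is the inverse image of the corresponding function on $\widetilde{\mathcal N}_{p'}$ or $\widetilde{\mathcal N}_{p''}$.*

*Proof:* Use induction on $n+\deg\beta$. The conditions are local and affine-linear, so it suffices to satisfy them near one point $(p,y)$. If (a) applies at this point, the prescribed constant satisfies both conditions nearby, by induction.

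Otherwise (a) is void nearby, and (b) prescribes the holomorphic Taylor series along each divisor $q_e=0$. These series agree on intersections, by induction and because contractions commute. Apply Borel's lemma to one divisor after another, coefficientwise in the polar variables. ∎

Fix a function $g$ on $\mathbb C$, supported in the unit disc, such that $\log|s|^2-g(s)$ is smooth. For $j\in S_p$ belonging to $y$, put $\chi_j=\chi_y$. For small $\epsilon>0$ define
$$\Phi_j=\log|s_j|^2-\chi_j\,g(s_j/\epsilon),\qquad \Theta_j=\frac1{2\pi i}\bar\partial\partial\Phi_j,\qquad\Theta=\prod_{j\in S_p}\Theta_j. \tag{3.5.2}$$

The factors with $j\in S^0_p$ are smooth. The other factors are singular in independent coordinates, so their product is defined. The current $\Theta$ has type $(|S_p|,|S_p|)$, is killed by $\partial$ and $\bar\partial$, and is supported where all $|s_j|\le\epsilon$.

If $\chi_j=0$, then $\Theta_j=[s_j=0]$. Hence the currents $\Theta$ are compatible with direct image under (3.3.3). By (3.5.1)(b), on the completion along an essential node,
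$$\Theta=\Theta'\wedge\Theta''. \tag{3.5.3}$$

## 4. The instanton operations

**(4.1) Definition of the operations.** We first recall the calculus of principal values [HL]. Let $\Omega$ have smooth coefficients and holomorphic poles along the divisors $q_e=0$. Then $\operatorname{pv}\Omega$ is the value at $\sigma=0$ of the analytic continuation of $|\prod q_e|^{2\sigma}\Omega$. It does not depend on the equations of the divisors, and it commutes with $\partial$ and with multiplication by smooth forms.

Put $R_e(q_e^{-k}\alpha)=\bar\partial(q_e^{-k})\wedge\alpha$, for $\alpha$ without a pole along $q_e=0$. This is an odd operation. The current $\bar\partial(q_e^{-k})$ is killed by $q_e^k$, $\bar q_e$ and $d\bar q_e$, so $R_e\Omega$ lives on the formal completion along $q_e=0$. One has
$$\bar\partial\operatorname{pv}\Omega=\operatorname{pv}\Bigl(\bar\partial\Omega+\sum_eR_e\Omega\Bigr). \tag{4.1.1}$$
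These are statements about one variable at a time, and they apply unchanged to delta-forms. Define $R_q$ in the same way.

Let $a_1,\dots,a_n\in V$. Let $\omega$ be an algebraic form of top degree on the space of distinct points $z_1,\dots,z_{n-1}\in\mathbb C^*$; for $n=1$ take $\omega=1$. On $\mathcal D_p$ consider
$$\Omega=\Theta\wedge\omega\wedge\operatorname{ev}_1^*a_1\langle\lambda_1\rangle\wedge\dots\wedge\operatorname{ev}_n^*a_n\langle\lambda_n\rangle .$$
Thus the $i$-th input is read in the coordinate $t-z_i$. By (2.3.2) and (3.1.3), the only poles are along $q$ and the $q_e$. In $R_q\Omega$, the product of $\bar\partial(q^{-k})$ with the inputs is defined as a single inverse image under the transversal map of (3.4.1)(a).

Choose a finite partition of unity $(\psi_p)$ in $\mathcal F$, subordinate to our charts, and put
$$\ell_{n,\beta}(\omega;a_1,\dots,a_n)=\int\Omega:=\sum_p\frac1{|\operatorname{Aut}p|}\operatorname{out}_*\bigl(\psi_p\operatorname{pv}R_q\Omega\bigr). \tag{4.1.2}$$
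Put also $\ell_{1,0}=\bar\partial$.

As $\epsilon\to0$, the support of $\Theta$ shrinks to the compact space $\mathcal M_{n,\beta}$. So for small $\epsilon$ each summand has compact support in $\mathcal N_p$. For the same reason, the finitely many identifications of germs that we use hold on these supports. The bound on $\epsilon$ does not depend on $\omega$ or the $a_i$.

By (3.4.1)(a) and the remark after (2.2.1), the result lies in $V$. By (3.3.3), it does not depend on the partition of unity.

Replacing $t$ by $\lambda t$, and $q$ by $\lambda q$, defines an action of $\mathbb C^*$ on $\mathcal D_p$ over $\widetilde{\mathcal N}_p$. It multiplies the $z_i$ and the $\lambda_i$ by $\lambda$, and $\operatorname{out}$ is equivariant. Write $\Omega\langle\lambda\rangle$ for the inverse image under the action. Then
$$\int\Omega\langle\lambda\rangle=\Bigl(\int\Omega\Bigr)\langle\lambda\rangle. \tag{4.1.3}$$
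In particular, if $a_i$ has weight $h_i$, then (4.1.2) has weight $\sum h_i-\deg\omega$, where $\deg z_i=\deg dz_i=1$.

The current $\Theta$ reduces the relative dimension of $\mathcal N_p$ over $X$ to $c_1\cdot\beta+n-2$. Counting types shows that $\ell_{n,\beta}(\omega;-)$ has bidegree
$$(-c_1\cdot\beta,\ 2-n-c_1\cdot\beta). \tag{4.1.4}$$

**(4.2) The quadratic relations.** For a nonempty $A\subset\{1,\dots,n\}$, substitute $z_j=z'_A+z''_j$ for $j\in A$, with $z''_{\max A}=0$. Expand
$$\omega=\sum\omega''(z'')\wedge\omega'(z')$$
in terms of increasing degree in $z''$.

**(4.2.1) Theorem.** *For $n\le3$ and $\deg\beta\le m$,*
$$\sum_{A}\ \sum_{\beta'+\beta''=\beta}\ \sum\ \pm\,\ell_{n',\beta'}\bigl(\omega';\dots,\ell_{n'',\beta''}(\omega'';(a_j)_{j\in A}),\dots\bigr)=0.$$
*The sign is the Koszul sign for reordering the word $\ell''\omega''\omega'a_1\cdots a_n$, where the symbol $\ell''$ is odd.*

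The sum is finite because $V$ has no negative weights.

*Proof:* We have $\bar\partial\Theta=0$ and $\sum\bar\partial\psi_p=0$. Since $R_q$ is odd, (4.1.1) gives
$$\bar\partial\int\Omega+\int\bar\partial\Omega+\sum_e\int R_e\Omega=0 .$$
The first two terms are the terms of the theorem which contain $\ell_{1,0}$. The last sum runs over the types $(A,\beta'')$ of essential nodes, and these index the remaining terms.

Fix one type. By (3.4.1)(b), $R_e\Omega$ lives on $\mathcal D_{p'}\times_{\mathcal L}\mathcal D_{p''}$, where $R_e=R_{q''}$. Put $\lambda=\lambda'_A$. By (3.1.2),
$$\omega=\sum\omega''(\lambda z'')\wedge\omega'(z').$$
This series converges $q_e$-adically: $q_e$ divides each $z''_j$, and each $\lambda/(z'_A-z'_k)$ is regular by (3.1.3). Using also $\lambda_j=\lambda\lambda''_j$ and (3.5.3), we obtain
$$R_e\Omega=\sum\pm\,R_{q''}\bigl(\Omega''\langle\lambda\rangle\bigr)\wedge\Theta'\wedge\omega'\wedge\prod_{k\notin A}\operatorname{ev}_k^*a_k\langle\lambda'_k\rangle .$$
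Here $\Omega''$ is the integrand of $b=\ell_{n'',\beta''}(\omega'';(a_j)_{j\in A})$.

The remaining essential nodes are those of $p'$ and $p''$, and $\operatorname{Aut}p=\operatorname{Aut}p'\times\operatorname{Aut}p''$. Use the partition of unity $\psi_{p'}\psi_{p''}$, and push forward first to $\mathcal D_{p'}$. Apply (2.2.1)(c) to the transversal map $\mathcal D_{p'}\to\widehat{\mathbb A}^1\times\mathcal L^{n'}$ and the fibration which is $\operatorname{out}:\mathcal D_{p''}\to\mathcal L$ on the factor $A$. By (4.1.3), the first factor above is replaced by $\operatorname{ev}_A^*b\langle\lambda'_A\rangle$. What remains is the integrand of $\ell_{n',\beta'}$ with $b$ in position $A$. ∎

On $\mathbb V^{(m)}=V\otimes\Lambda_m$ define
$$\mathsf d=\sum_\beta Q^\beta\ell_{1,\beta},\qquad a_{(k)}b=\sum_\beta Q^\beta\,\ell_{2,\beta}\Bigl(\frac{z^k\,dz}{2\pi i};a,b\Bigr).$$

**(4.2.2) Corollary.** *We have $\mathsf d^2=0$, and $\mathsf d$ is a derivation of all the products. On the cohomology $\mathbb H^{(m)}$ of $\mathsf d$, the products satisfy the Borcherds identity, and $\partial$ acts as a derivation.*

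*Proof:* The first two assertions are the cases $n=1,2$ of (4.2.1). For $n=3$ take cocycles $a,b,c$ and $\omega=\varphi(z_1,z_2)\,dz_1dz_2$. The terms containing $\ell_3$ are zero or exact. Put $Y(a,z)=\sum a_{(k)}z^{-k-1}$. The subsets $\{2,3\}$, $\{1,3\}$ and $\{1,2\}$ then give
$$\operatorname{Res}\varphi\,Y(a,z_1)Y(b,z_2)c-(-1)^{|a||b|}\operatorname{Res}\varphi\,Y(b,z_2)Y(a,z_1)c=\operatorname{Res}\varphi\,Y(Y(a,z_1-z_2)b,z_2)c .$$
In the three terms, $\varphi$ is expanded for small $z_2$, small $z_1$, and small $z_1-z_2$, respectively. This is the Borcherds identity.

Finally, $\partial\Theta=0$ and $\partial\omega=0$, and $\partial$ anticommutes with $\int$. So it anticommutes with $\mathsf d$ and is a derivation of the products. ∎

**(4.3) Independence of the choices.** Call the windows together with $\rho,\chi,\epsilon$ a *datum of level $m$*.

**(4.3.1) Proposition.** *Up to canonical isomorphism, $\mathbb H^{(m)}$ with its products and $\partial$ does not depend on the datum.*

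*Proof:* Let the datum vary over a cube $B$, replacing $\mathcal M_{n,\beta}$ by $B\times\mathcal M_{n,\beta}$ throughout. We require only that, over each point of $B$, the windows on which $\rho\ne0$ be disjoint. Replace $\bar\partial$ by $\bar\partial+d_B$, also in (3.5.2), and replace $V$ by smooth $V$-valued forms on $B$. The preceding proofs are unchanged.

Restriction to a point of $B$ preserves all the operations. Modulo $\mathfrak m$ it is a quasi-isomorphism, by the Poincaré lemma. Hence it is a quasi-isomorphism. Thus a path of data gives an isomorphism, and homotopic paths give the same one.

It remains to extend to $B$ a family $\rho_0,\chi_0$ given near $\partial B$. By (3.2.1), choose new windows disjoint from all the old ones, and a function $\rho_1$ for them. Put $\rho=\theta_0\rho_0+\theta_1\rho_1$, where $\theta_0,\theta_1:B\to[0,1]$ satisfy $\max(\theta_0,\theta_1)=1$. We take $\theta_0$ supported where $\rho_0$ is defined, and $\theta_1=0$ near $\partial B$. The proof of (3.5.1) extends $\chi_0$. Take $\epsilon$ small enough for the whole family. Different small values of $\epsilon$ are compared by letting it vary over an interval.

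Applying this to an interval and to a square proves the proposition. ∎

A datum of level $m+1$ is also one of level $m$. We thus get canonical homomorphisms $\mathbb H^{(m+1)}\to\mathbb H^{(m)}$.

## 5. Identification of the vertex algebra

**(5.1) Constant maps.**

**(5.1.1) Proposition.** *The algebra $\mathbb H^{(0)}$ is $H$ with its usual products.*

*Proof:* For $\beta=0$ there are no good points, $\Theta=1$, and the operations are local on $X$. They are chain maps of Dolbeault resolutions, so it suffices to treat holomorphic local sections. On these, $\ell_{3,0}$ vanishes by (4.1.4), and the Borcherds identity holds exactly. Hence it suffices to compute $Y(a,z)$ for generators $a$.

Take $n=2$, $w=1/t_2$ and $t_1=t_2-1$. Then $z=\lambda_1=\lambda_2=q$. A stable disc is a series
$$x(t)=\sum_{k\ge0}\gamma_kt^k+\sum_{k>0}A_k(t-z)^{-k}+\sum_{k>0}B_kt^{-k},$$
with nilpotent coordinates $z^{-k}A_k$ and $z^{-k}B_k$. The inputs are its expansions at $z$ and at $0$. The output is its expansion in powers of $z/t$. Because of the factor $dz$, we may treat $z$ as a constant. So $Y(a,z)b$ is the direct image of the product of the inputs, computed over $\mathbb C((z))$.

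For $a=1$, the first input sets $A_k=0$, and the output equals the second input. Thus $Y(1,z)=\operatorname{id}$. In the same way, $F(\gamma_0)$ and $d\gamma_0$ give multiplication by $F(\gamma(z))$ and $d\gamma(z)$.

Next consider the vector field $\delta x=(t-z)^{-1}$. On the first input, the output and the second input it induces, respectively,
$$\frac{\partial}{\partial\gamma_{-1}},\qquad\sum_{k<0}z^{-k-1}\frac{\partial}{\partial\gamma_k},\qquad-\sum_{k\ge0}z^{-k-1}\frac{\partial}{\partial\gamma_k}.$$
Apply its Lie derivative, or contraction with it, to the integrand for $a=1$. This shows that the remaining generators act by (2.3.1). ∎

**(5.2) Weight zero.** The space $V_0$ consists of the smooth forms on $X$, and $a\langle\lambda\rangle=a$ for $a\in V_0$. For $n=1$ the integrand has no pole along $q$. So $\mathsf d=\bar\partial$ in weight zero.

For $n=2$, (3.1.3) gives $R_q(dz/2\pi iz)=[q=0]$. Hence, for harmonic forms $a,b,c$,
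$$\int_X(a_{(-1)}b)\wedge c=\sum_\beta Q^\beta\sum_p\frac1{|\operatorname{Aut}p|}\int_{\mathcal N_p}\psi_p\,\Theta\wedge\alpha,\qquad\alpha=\operatorname{ev}_1^*a\wedge\operatorname{ev}_2^*b\wedge\operatorname{ev}_\infty^*c .$$

**(5.2.1) Proposition.** *The coefficient of $Q^\beta$ is the pairing of $\alpha$ with $[\mathcal M_{2,\beta}]^{\mathrm{vir}}$. Thus $\mathbb H_0^{(m)}$ is the small quantum cohomology of $X$ over $\Lambda_m$.*

*Proof:* Write $\mathcal M=\mathcal M_{2,\beta}$. We recall the definition of the virtual class [BF], [Be]. The intrinsic normal cone $\mathfrak C$ of $\mathcal M$ over $\mathfrak M$ lies in the vector bundle stack $\mathfrak E=h^1/h^0(R\pi_*f^*T_X)$. Choose a presentation $F\to\mathfrak E$ by a vector bundle, and let $C_F\subset F$ be the preimage of $\mathfrak C$. The required pairing is $\int_{C_F}\tau\wedge\alpha$, for any Thom form $\tau$ of $F$.

By Stokes' formula, our coefficient does not depend on $\epsilon$. Substitute $s=\epsilon\sigma$. We are then integrating over the graphs $\{s=\epsilon\sigma\}\subset\mathcal N_p\times\mathbb C^{S_p}$, and $\Theta$ becomes the fixed current
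$$\Theta^1=\prod_j\frac1{2\pi i}\bar\partial\partial\bigl(\log|\sigma_j|^2-\chi_jg(\sigma_j)\bigr).$$
As $\epsilon\to0$, the graphs specialize to the normal cone $C_p$ of $\mathcal M$ in $\mathcal N_p$. By (3.3.2)(b), this cone is the preimage of $\mathfrak C$ under $\mathcal M\times\mathbb C^{S_p}\to\mathfrak E$.

To pass to the limit we must control the singularities of $\Theta^1$. Write $s=(s^0,s^1)$, where $s^0$ is indexed by $S_p^0$, and choose coordinates $(\nu,s^1)$ on $\mathcal N_p$. Then $s^0=s^0(\nu,0)+Ms^1$ for a holomorphic matrix $M$. After replacing $\sigma^0$ by $\sigma^0-M\sigma^1$, the whole family of graphs is a product with the $\sigma^1$-space. The current $\Theta^1$ is singular only in the variables $\sigma^1$. So the integrals converge, and our coefficient is the integral of $\Theta^1\wedge\alpha$ over the $C_p$, summed with the partition of unity.

Let $C_{p,F}\subset F\oplus\mathbb C^{S_p}$ be the preimage of $\mathfrak C$ under the sum of the two maps to $\mathfrak E$. These cones are compatible with (3.3.3). Each is locally a product with $\mathbb C^{S_p}$, because $F\to\mathfrak E$ is surjective. We can therefore integrate $\tau\wedge\Theta^1\wedge\alpha$ over them, even after multiplying all $\chi_j$ by a constant in $[0,1]$. By Stokes' formula, the result depends neither on this constant nor on $\tau$.

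For the constant $0$ we get $\int_{C_F}\tau\wedge\alpha$. For the constant $1$, concentrate $\tau$ at the zero section. Since $\mathbb C^{S_p^0}\to\mathfrak E$ is surjective, $C_{p,F}$ is locally a product with the fibre of $F$ and the $\sigma^1$-space. The limit is therefore the integral over the $C_p$. ∎

**(5.3) The vacuum.**

**(5.3.1) Proposition.** *$\mathbb H^{(m)}$ is a vertex algebra with vacuum $1$.*

*Proof:* For $k\ge0$ we have $1_{(k)}1=0$ by weights, and $1_{(-1)}1=1$ by (5.2.1). By the Borcherds identity, the modes of $E=Y(1,z)$ commute, and $E^2=E$. Differentiating gives $E'=2EE'$. Multiplying by $E$ gives $EE'=0$, so $E'=0$. Thus $E$ is the constant idempotent $1_{(-1)}$.

By (5.1.1), the chain maps $a\mapsto1_{(-1)}a$ and $a\mapsto a_{(-1)}1$ are quasi-isomorphisms modulo $\mathfrak m$. Hence they induce bijections of $\mathbb H^{(m)}$. It follows that $E=\operatorname{id}$ and that $Y$ is injective.

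The Borcherds identity now gives $Y(a_{(k)}1,z)=0$ for $k\ge0$, and $Y(a_{(-1)}1,z)=Y(a,z)$. Therefore $a_{(k)}1=0$ for $k\geq 0$, and $a_{(-1)}1=a$. Also $a_{(k)}b=0$ for large $k$, by weights. Together with the Borcherds identity, these are the axioms of a vertex algebra [K, §4.8]. ∎

We write $T$ for the translation operator.

**(5.4) The conformal structure.** We correct the operators $G_k$ of (2.3). Fix $k\in\mathbb Z$ and $n\le2$, and let $\eta^2=0$.

Deform a stable disc as follows. Keep the curve, punctured at its marked points, and the map on it. Replace $t$ by $t-\eta t^{k+1}$. Replace $t_i=(t-z_i)/\lambda_i$ and $w=q/t$ accordingly, with $q,z_i,\lambda_i$ fixed, and fill in the punctures using the new coordinates. On the annulus, apply $t^{k+1}\partial_t$.

Off the divisors $q_e=0$, the new $t$ has a single simple pole and takes the value $z_i$ at $x_i$. So the new coordinates are again those of (3.1). The expansions of $t^{k+1}\partial_t$ in $t_i$ and $w$ have poles of bounded order along $q\prod q_e=0$; for $n=2$ this uses the regularity of $\lambda_1/z_1$. We obtain a meromorphic vector field $\xi_k$ on $\mathcal D_p$, with poles only along this divisor.

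By construction, $\xi_k$ kills the $z_i$ and the $s_j$. It induces $t^{k+1}\partial_t$ on the output and on the last input. For $n=2$, on the first input it induces
$$\sum_{j\ge0}\binom{k+1}{j}z_1^{k+1-j}\,(t-z_1)^j\partial_t . \tag{5.4.1}$$
Along an essential node, the two punctured pieces and the maps on them are again unchanged. So $\xi_k$ induces $\xi_k$ on the outer disc. On the inner disc, read in the coordinate $t-z'_A$, it induces $\xi_k$ if $n\in A$. If $n\notin A$, it induces the combination of the $\xi_{j-1}$ given by (5.4.1).

Put
$$\Xi_k=-\frac1{2\pi i}\sum_j\xi_k(\chi_j)\,g(s_j/\epsilon)\prod_{l\ne j}\Theta_l .$$
Only indices with nonconstant $\chi_j$ contribute. Hence $\Xi_k$ is defined, and is compatible with (3.3.3), just as $\Theta$ is. From (3.5.2) we get $\iota_{\xi_k}\Theta=-\bar\partial\Xi_k$ off the poles.

Define $\kappa^k_{n,\beta}$ by (4.1.2) with $\Xi_k$ in place of $\Theta$, and set
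$$\mathsf G_k=G_k+\sum_{\beta\neq0} Q^\beta\kappa^k_{1,\beta}.$$
This operator lowers the weight by $k$. For $n=1$ the field $\xi_0$ is the rescaling of (4.1), which kills $\chi$. Thus $\mathsf G_0=G_0$.

**(5.4.2) Proposition.** *$\mathsf G_k$ anticommutes with $\mathsf d$, and on $\mathbb H^{(m)}$*
$$[\mathsf G_k,Y(a,z)]=\sum_{j\ge0}\binom{k+1}{j}z^{k+1-j}\,Y(\mathsf G_{j-1}a,z).$$

*Proof:* First we claim that $\int\iota_{\xi_k}\Omega=-G_k\int\Omega$. Choose a power $\Delta$ of $q\prod q_e$ such that $\Delta\xi_k$ is holomorphic. Pairing with test forms gives $\operatorname{out}_*\iota_{\Delta\xi_k}=G_k\operatorname{out}_*\Delta$. Apply this identity to $\psi_p\operatorname{pv}R_q(\Omega/\Delta)$ to obtain the claim.

Now write $\Omega=\Theta\wedge\Omega_0$, and repeat the proof of (4.2.1) with $\Xi_k$ in place of $\Theta$. There is one additional term,
$$\int\bar\partial\Xi_k\wedge\Omega_0=G_k\int\Omega+\int\Theta\wedge\iota_{\xi_k}\Omega_0 .$$
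Its last part applies $G_k$ to the last input and, for $n=2$, the combination (5.4.1) of the $G_{j-1}$ to the first.

Along an essential node, (3.5.3) is replaced by $\Xi_k=\Xi'_k\wedge\Theta''+\Theta'\wedge\Xi''$, where $\Xi''$ belongs to the field induced on the inner disc. The series (5.4.1) converges $q_e$-adically here, because $\xi_{j-1}(\chi'')$ is divisible by $q_e^{j-1}$. So the residues are composites of one $\ell$ and one $\kappa$, with the same coefficients as in the additional term.

For $n=1$ the resulting relation is $[\mathsf d,\mathsf G_k]=0$. For $n=2$ it is the stated formula, up to the homotopy $\sum Q^\beta\kappa^k_{2,\beta}$. ∎

**(5.4.3) Corollary.** *Put $\mathsf g=\mathsf G_{-2}1$. Then $L=\partial\mathsf g$ is a conformal vector of $\mathbb H^{(m)}$, of central charge zero.*

*Proof:* Apply (5.4.2) with $k=-2$ to the vacuum, and use skew-symmetry:
$$e^{-zT}\,\mathsf G_{-2}\,e^{zT}a-Y(\mathsf g,-z)a=-\sum_{j\ge0}(-z)^{-j-1}\mathsf G_{j-1}a .$$
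Comparing polar parts gives $\mathsf g_{(j)}=\mathsf G_{j-1}$ for $j\ge0$. Hence $L_{(1)}=[\partial,G_0]$ is the weight operator.

Since the products respect the weight grading,
$$[L_{(1)},Y(a,z)]=z\,Y(Ta,z)+Y(L_{(1)}a,z).$$
Comparison with the commutator formula gives $L_{(0)}=T$.

By Hodge theory, $\partial$ vanishes on $\mathbb H_0^{(m)}$. So $L_{(3)}L=\partial(\mathsf g_{(3)}L)=0$. Skew-symmetry gives $2L_{(2)}L=TL_{(3)}L=0$, and the higher products vanish by weights. These are the Virasoro relations with central charge zero. ∎

All of (5.4) works over the cubes of (4.3). So $\mathsf g$ and $L$ are independent of the datum, and are compatible with the maps $\mathbb H^{(m+1)}\to\mathbb H^{(m)}$.

**(5.5) Proof of Theorem 2.1.1.** Put $\mathbb H_h=\varprojlim_m\mathbb H_h^{(m)}$. By (4.3.1) and (5.3.1), $\mathbb H=\bigoplus\mathbb H_h$ is a vertex algebra over $\Lambda$, independent of the choices.

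By the homological perturbation lemma, $\mathbb V_h^{(m)}$ is homotopy equivalent to a complex $(H_h\otimes\Lambda_m,D^{(m)})$ with $D^{(m)}\equiv0$ modulo $\mathfrak m$. The bidegrees are given by (4.1.4). Transfer the products to these complexes.

A quasi-isomorphism between two such complexes is an isomorphism, by Nakayama's lemma. So the proof of (4.3.1) identifies the reduction of $D^{(m+1)}$ with $D^{(m)}$, and identifies the products up to homotopy. Isomorphisms of the underlying free modules, and homotopies, lift from $\Lambda_m$ to $\Lambda_{m+1}$. We may therefore choose the differentials and the products compatibly for all $m$.

In the limit we obtain $D$ and products on $H\otimes\Lambda$. In each weight the finite stages are finite-dimensional, so cohomology commutes with the limit. Together with (5.1.1), this proves (a).

Part (b) is (5.2). Part (c) follows from (5.4.3): the identity $[\partial,G_0]=h$ makes $\partial$ acyclic in positive weight, and $\partial$ is zero in weight zero.

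If $c_1=0$, then $D$ has bidegree $(0,1)$. So for each weight and fermion number, the Euler characteristic over $\operatorname{Frac}\Lambda$ equals that of $H$. The generating series of these numbers is the elliptic genus, up to the usual normalization [BL]. This proves (d). ∎

In particular, $\mathbb H$ has infinite rank for the quintic threefold, whose elliptic genus has infinitely many nonzero coefficients.

**(5.6) Example: the case $X=\mathbb P^1$.** We show that $D\ne0$. The space $\mathcal M_{1,1}$ is $\mathbb P^1\times\mathbb P^1$, with coordinates $x=f(x_1)$ and $x'=f(x_\infty)$. It satisfies (3.3.2)(a) without perturbation. Deforming $\chi$ to zero, we may therefore compute $D_1$ on $\mathcal M_{1,1}$ itself.

The part of $\Omega_X^{ch}$ of weight $1$ and fermion number $2$ is $K_X^{2}$. Represent a class in $H^1(X,K_X^2)$ by $a=F\wedge d\gamma_1\wedge d\gamma_0$, where $F$ is a $(0,1)$-form. Then $D_1a$ has weight $1$ and bidegree $(0,0)$. Its image in $H^0(X,T_X)$ is the coefficient of $\partial/\partial\gamma_{-1}$, which we find, up to sign, by multiplying by $\gamma_{-1}=qu_1$.

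On a smooth curve take $f=(x+x't_1)/(1+t_1)$ and $w=1/t_1$. Then $\lambda_1=q$. On the core, the derivative at the input is $x'-x$, and $u_1=x-x'$. The polar part of $qu_1\Omega$ is therefore $\pm(x-x')^2F\wedge dx\wedge dq/q$. Up to a nonzero constant, the image of $D_1a$ is
$$\Bigl(\int_{x\in\mathbb P^1}(x-x')^2\,F(x)\wedge dx\Bigr)\frac{\partial}{\partial x'} .$$
By Serre duality, this map $H^1(X,K_X^2)\to H^0(X,T_X)$ is an isomorphism. So $D_1\neq0$.
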